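\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ls}{\lesssim}
\newcommand{\N}{\mathcal N}

\title{Convergence and non-convergence of the Barrett--Garcke--N\"urnberg algorithm for Willmore flow of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limit of the fully discrete, piecewise linear algorithm of Barrett, Garcke and N\"urnberg for Willmore flow of closed surfaces, for step sizes $h^{2-\eps}\le\tau\le h^\eps$. For arbitrary quasi-uniform initial triangulations the meshes stay regular for a positive time, and subsequences converge to a flow whose normal velocity is the Willmore velocity plus $HD$. Here $H$ is the mean curvature and $D\ge0$ is a defect that depends on the meshes. With the weak discrete Weingarten map, the algorithm fails to converge to Willmore flow on meshes made by uniform newest vertex bisection, for every initial surface. On uniformly red-refined meshes it converges for as long as the flow is smooth and embedded. If the Weingarten map is replaced by the angle defect, it converges on all quasi-uniform meshes. The stability analysis reconstructs a smooth surface from the numerical solution in every step and uses no exact solution.
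\end{abstract}

\section{Introduction}

The bending energy of a closed surface $\Ga\subset\R^3$ with mean curvature $H$ is $\frac12\int_\Ga H^2$. Its $L^2$ gradient flow, the \emph{Willmore flow}, has the normal velocity
\begin{equation}\label{willmore}
V=\Delta_\Ga H+Q,\qquad Q=H|A|^2-\tfrac12H^3,
\end{equation}
where $A$ is the Weingarten map. It is the basic model for the relaxation of vesicles and biomembranes. Smooth initial surfaces have a smooth solution for a short time \cite{Simonett}.

Finite element algorithms for \eqref{willmore} on flat triangles go back to Rusu \cite{Rusu}, Dziuk \cite{Dziuk} and Barrett, Garcke \& N\"urnberg \cite{BGN07,BGN08}. The last of these, the BGN algorithm, needs one linear solve per step and redistributes the nodes tangentially. It is the starting point of a large literature; see \cite{BGN20}.

The first convergence proof for closed surfaces is due to Kov\'acs, Li \& Lubich \cite{KLL}. They analysed a different method, which discretizes evolution equations for the normal and the mean curvature by elements of degree at least two. They pointed out that the earlier algorithms appear to converge in computations, but that no proof was known. Hu \& Li \cite{HuLi} added a tangential velocity derived from the BGN method to this approach. For BGN methods themselves, convergence has been shown for curve shortening flow by Bai \& Li \cite{BaiLi25} (with stabilization), Y.~Li \cite{LiCurve} and Rao \cite{Rao}. For mean curvature flow of surfaces it has been shown by Y.~Li \cite{LiSurf}, with elements of degree at least six and $\tau\sim h^2$. We know of no published convergence or non-convergence theorem for the BGN algorithm for Willmore flow of closed surfaces.

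It is known that curvatures computed from flat triangles need not converge strongly \cite{Heine,HPW}, and that minimizers of piecewise linear bending energies can be wrong \cite{ChenYu}. These facts do not decide what a flow algorithm does. The algorithm moves the vertices, and we shall see that its first step already removes the oscillations of the discrete mean curvature.

\emph{The objective of this article is to determine which flow the BGN algorithm computes.} It computes
\begin{equation}\label{limit}
V=\Delta_\Ga H+Q+HD,
\end{equation}
where $D\ge0$ measures the oscillations that remain in the trace-free part of the discrete Weingarten map. Whether $D$ vanishes depends on how the mesh was refined. On red-refined meshes it does. On bisection meshes the limit is never the Willmore flow. For example, the Clifford torus, which is stationary, starts to move with velocity $Q/8$. Computing $|A|^2$ from the angle defect removes the error on all meshes.

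Since the limit is not known in advance, we cannot compare with an exact solution. The key idea is to construct, in every step, a $W^{4,p}$ surface that lies within almost $O(h^2)$ of the polyhedron. These surfaces satisfy the implicit Euler discretization of a fourth-order equation with a rough forcing term. The mesh stays regular if their velocity is integrable in time with values in a H\"older space. This follows from H\"older continuity in time of the forcing, which in turn follows from the regularity of the mesh. The loop closes on a time interval independent of $h$.

The construction is a nonlinear variant of the elliptic reconstruction of Makridakis \& Nochetto \cite{MN}. Measuring errors by the distance to a surface follows Bai \& Li \cite{BaiLi24}. The elliptic problem that governs the tangential motion was identified in \cite{HuLi} and is also used in \cite{LiSurf}.

The paper is organized as follows. Section~\ref{sec:alg} describes the algorithm and the meshes, and Section~\ref{sec:main} states the results. Section~\ref{sec:stab} proves stability. Section~\ref{sec:cons} computes the defect and proves the theorems. A geometric lemma is proved in the Appendix.

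\section{The finite element algorithm}\label{sec:alg}

\subsection{Basic notions and notation}

Smooth surfaces are closed, connected and embedded. On such a surface $S$ we write $n$ for the outer normal, $P=I-n\otimes n$, $A=\nb n$, $H=\operatorname{tr}A$, and $K$ for the Gaussian curvature. Thus $-\Delta\,\id=Hn$ and $|A|^2=H^2-2K$. The signed distance to $S$ is $d$, the closest point projection is $\pi$, and $a(f,g)=\int_S\nb f\cdot\nb g$. The norms of $L^r$ and $W^{k,r}$ are $\|\cdot\|_r$ and $\|\cdot\|_{k,r}$, and $r'$ is the conjugate exponent.

A \emph{polyhedron} $\Ga_h$ is a closed oriented surface made of flat triangles, with vertices $x_i$ and piecewise constant normal $\nu_h$. It is \emph{$\mu$-regular} if all triangles have diameter at most $\mu h$ and inradius at least $h/\mu$. The space $S_h$ of continuous piecewise linear functions has the nodal basis $\phi_i$ and the interpolation operator $I_h$. We set $M_i=\int_{\Ga_h}\phi_i$ and
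\[
a_h(f,g)=\int_{\Ga_h}\nb_{\Ga_h}f\cdot\nb_{\Ga_h}g,\qquad
(f,g)_h=\sum_T\frac{|T|}3\sum_{x_i\in T}(f\cdot g)|_T(x_i).
\]
The vertex normal $\bar\nu_h\in S_h^3$ has the nodal values $\bar\nu_i=M_i^{-1}\int_{\Ga_h}\phi_i\nu_h$.

\subsection{The fully discrete scheme}

Let $t_m=m\tau$. Given $\Ga_h=\Ga_h^m$ and $H_h=H_h^m\in S_h$, let $x$ be the identity on $\Ga_h$. Find $x^+=x+\tau v\in S_h^3$ and $H_h^+\in S_h$ such that
\begin{subequations}\label{bgn}
\begin{align}
(v\cdot\nu_h,\vphi)_h+a_h(H_h^+,\vphi)&=(f_h,\vphi)_h&&\text{for all }\vphi\in S_h,\label{bgn1}\\
a_h(x^+,\vphi)&=(H_h^+\nu_h,\vphi)_h&&\text{for all }\vphi\in S_h^3,\label{bgn2}
\end{align}
\end{subequations}
where $f_h=I_h\bigl(H_hZ_h-\frac12H_h^2H_h^+\bigr)$. Then $\Ga_h^{m+1}=x^+(\Ga_h)$, and $H_h^{m+1}$ has the nodal values of $H_h^+$. The function $Z_h\in S_h$ approximates $|A|^2$. We consider three choices for its nodal values.
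\begin{itemize}
\item[(a)] \emph{Weak Weingarten map:} $Z_i=|W_i|^2$ with $W_i=M_i^{-1}\int_{\Ga_h}\bigl(H_i\phi_i\,\nu_h\otimes\nu_h-\nb_{\Ga_h}\phi_i\otimes\nu_h\bigr)$.
\item[(b)] \emph{Gradient of the vertex normal:} $Z_i=M_i^{-1}\int_{\Ga_h}\phi_i\,|\nb_{\Ga_h}\bar\nu_h|^2$.
\item[(c)] \emph{Angle defect:} $Z_i=H_i^2-2K_i$, where $M_iK_i$ is $2\pi$ minus the sum of the angles at $x_i$.
\end{itemize}
Choices (a) and (b) give the algorithm of \cite{BGN08}, see \cite[Section~9.2]{BGN20}, written with the opposite sign of the curvature. Choice (a) is the mass-lumped form of Heine's formula \cite{Heine} and is the version recalled in \cite[Section~2.3]{KLL}. Choice (c) is our modification. The angle defect itself is classical, as is its weak convergence \cite{CMS}.

\subsection{Initial meshes}

Let $\Ga^0$ be a smooth surface. Initial data are \emph{admissible} if, uniformly in $h$, the polyhedron $\Ga_h^0$ is $\mu_0$-regular and $H_h^0$ is bounded, the vertices lie on $\Ga^0$, and $\pi:\Ga_h^0\to\Ga^0$ is an orientation-preserving homeomorphism.

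A \emph{macro triangulation} is a homeomorphism from a fixed simplicial surface onto $\Ga^0$ that is a smooth immersion on each closed face. We refine the faces, map the new vertices to $\Ga^0$, and put $h=2^{-\ell}$. For large $\ell$ each of the following rules gives admissible meshes.
\begin{itemize}
\item \emph{Red meshes:} $\ell$ times, split each triangle into four congruent ones.
\item \emph{Bisection meshes:} apply $2\ell$ rounds of newest vertex bisection, with any initial labelling. View a face as a right isosceles triangle whose hypotenuse is the refinement edge. The result is the union jack pattern, a square lattice whose diagonals join the points with even coordinate sum.
\item \emph{Centroid meshes:} split each triangle of a red mesh into three at its centroid.
\end{itemize}

\section{Convergence and non-convergence of the algorithm}\label{sec:main}

Throughout, $\eps\in(0,1)$ is fixed, $p=10^4/\eps$, and
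\begin{equation}\label{steps}
h^{2-\eps}\le\tau\le h^\eps .
\end{equation}
We say that the numerical solution \emph{converges} to surfaces $\Ga(t)$ on $[0,T]$ if the Hausdorff distance between $\Ga_h^m$ and $\Ga(t_m)$, and the maximum norms of $\nu_h^m-n\circ\pi$ and $H_h^m-H\circ\pi$, tend to zero uniformly for $0<t_m\le T$.

\begin{theorem}\label{thm1}
Consider \eqref{bgn} with (a) or (b) and admissible initial data. There are $T_0,h_0,\mu>0$ such that for $h\le h_0$ and $t_m\le T_0$ the scheme is uniquely solvable and $\Ga_h^m$ is $\mu$-regular.

Every sequence $h\to0$ has a subsequence along which the numerical solution converges on $[0,T_0]$ to a solution $\Ga^*(t)$ of \eqref{limit} with $\Ga^*(0)=\Ga^0$. It is a normal graph over $\Ga^0$ of class $L^\infty(W^{4,p})\cap W^{1,\infty}(L^p)$. The defect $D\ge0$ is weakly continuous in time with values in $L^p$, and
\begin{equation}\label{defD}
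\sum_iM_i^mZ_i^m\psi(x_i^m)\to\int_{\Ga^*(t)}(|A|^2+D)\,\psi\qquad\text{for }\psi\in C(\R^3),\ m\ge1,\ t_m\to t .
\end{equation}
The limit is the Willmore flow if and only if $HD=0$.
\end{theorem}

By Gauss--Bonnet, $\int D$ is the limit of $\sum_iM_i(Z_i-H_i^2)+4\pi\chi(\Ga^0)$. The defect can therefore be monitored during a computation.

\begin{theorem}\label{thm2}
Let $\Ga^0$ be any smooth surface, with any macro triangulation and with Willmore flow $\Ga(t)$. Use (a) on bisection meshes, or (b) on centroid meshes. Then there are $c,T_1>0$ such that, in the Hausdorff distance,
\[
\liminf_{h\to0}\ \operatorname{dist}\bigl(\Ga_h^{\lfloor t/\tau\rfloor},\Ga(t)\bigr)\ge ct\qquad\text{for }0<t\le T_1 .
\]
For (a), let $e_1,e_2$ be the images of the legs of a face under the derivative of its parametrization, and let $A_{ab}=e_a\cdot Ae_b$. Then
\begin{equation}\label{D0}
D(0)=\tfrac18|\Theta|^2,\qquad
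\bigl(\Theta(e_a,e_b)\bigr)=\begin{pmatrix}\varrho-A_{11}&2A_{12}\\2A_{12}&\varrho-A_{22}\end{pmatrix},
\end{equation}
where $\varrho$ is the number that makes the bilinear form $\Theta$ trace-free on the tangent plane.
\end{theorem}

If $e_1,e_2$ are principal directions of equal length, then $|\Theta|^2=|A|^2-\frac12H^2$. The initial velocity of the limit is then $\Delta_\Ga H+\frac98Q$. This applies to the Clifford torus, parametrized by stereographic projection of $(e^{i\alpha_1},e^{i\alpha_2})/\sqrt2$, with a square macro grid cut by diagonals.

\begin{theorem}\label{thm3}
Let the Willmore flow $\Ga(t)$ be smooth and embedded on $[0,T]$. Use
\begin{itemize}
\item[(i)] (a) or (b) with admissible initial data on red meshes, or
\item[(ii)] (c) with arbitrary admissible initial data.
\end{itemize}
Then for small $h$ the scheme is uniquely solvable up to time $T$, the meshes are $\mu$-regular with $\mu$ independent of $h$, and the numerical solution converges to $\Ga(t)$ on $[0,T]$.
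\end{theorem}

We do not prove rates of convergence. The range \eqref{steps} excludes $\tau=O(h^2)$, where the tangential motion can rearrange the mesh on the scale of single triangles.

\section{Stability}\label{sec:stab}

We fix
\[
\eta=\eps/100,\qquad \gamma=1/p=\eta/100,\qquad\beta=2/p,\qquad\omega=h^{2-2\eta},
\]
and $h$ is always sufficiently small. We often use the following consequences of \eqref{steps}:
\[
h\le\tau^{1/2}h^{\eps/2},\qquad \omega\le h\tau^{1/2}\le\tau h^{\eps/2},\qquad\tau^{1/8}\le h^{12\eta}.
\]
By the Gagliardo--Nirenberg inequalities, $\|g\|_p\le s\le1$ and $\|g\|_{4,p}\le1$ imply
\begin{equation}\label{GN}
\|g\|_{j,p}\le Cs^{1-j/4},\qquad\|g\|_{C^j}\le Cs^{1-j/4-1/p}\quad(j\le3),\qquad\|g\|_{C^{2\gamma}}\le Cs^{1-\beta}.
\end{equation}

\subsection{Preparation: polyhedra near a smooth surface}

Fix a smooth reference surface $\Sigma$, with closest point projection $\Pi$, and a number $\mu$. Let $S[u]=\{y+u(y)n_\Sigma(y):y\in\Sigma\}$. We identify functions on $S[u]$ with functions on $\Sigma$. With $\lambda(u)=1/(n\cdot n_\Sigma)$, a normal velocity $V$ corresponds to $\partial_tu=\lambda(u)V$. The usual formula for the mean curvature of a graph gives
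\begin{equation}\label{graph}
\lambda(u)\,\Delta_{S[u]}H=-g^{ab}g^{cd}\nb^4_{abcd}u+b(u).
\end{equation}
Here $g$ is the metric of $S[u]$, the derivatives are those of $\Sigma$, and $b$ is a smooth function of the base point and of $u,\dots,\nb^3u$.

In this section $\|u\|_{C^3}\le2\delta$ and all polyhedra are $4\mu$-regular. The small number $\delta$ and the constants $C$ depend only on $\Sigma,\mu,\eps$. Constants $C_\Sigma$ depend only on $\Sigma$ and $\eps$.

We call $\Ga_h$ \emph{attached} to $S=S[u]$ if $|d|\le h^{2-\eta}$ on $\Ga_h$ and $\pi:\Ga_h\to S$ is an orientation-preserving homeomorphism. For the latter it suffices that $\pi$ has degree one and $\nu_h$ is close to $n$, because $\pi$ is then a branched covering of degree one. We identify functions on $\Ga_h$ and $S$ through $\pi$. Thus $x=\id+dn$, and we write $y_i=\pi(x_i)$. The Ritz projection $R_h$ onto $S_h$ is defined by $a_h(g-R_hg,\vphi)=0$ for $\vphi\in S_h$ and $\int_S(g-R_hg)=0$.

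\begin{lemma}\label{lem:geo}
Let $\Ga_h$ be attached to $S$. Then $|\nb d|\le Ch^{1-\eta}$ and $\nu_h=n-\nb d+O(\omega)$. The metrics of $\Ga_h$ and $S$ differ by $O(\omega)$. In particular, the ratio of the area elements is $J=1+O(\omega)$, and
\begin{equation}\label{pert}
|a_h(f,g)-a(f,g)|\le C\omega\|\nb f\|_r\|\nb g\|_{r'} .
\end{equation}
If $\delta$ is small, then for $r\in\{2,p,2p\}$, $\psi\in S_h$ and $g\in W^{1,r}$,
\begin{gather}
\|\nb\psi\|_r\le C\sup_{\vphi\in S_h}\frac{a_h(\psi,\vphi)}{\|\nb\vphi\|_{r'}},\label{infsup}\\
\|g-R_hg\|_r+h\|\nb(g-R_hg)\|_r\le Ch\inf_{\vphi\in S_h}\|\nb(g-\vphi)\|_r.\label{ritz}
\end{gather}
\end{lemma}

\begin{proof}
The distance function is bounded in $C^3$ near $S$. On each triangle $|\nb(d-I_hd)|\le Ch$ and $|\nb I_hd|\le Ch^{1-\eta}$. The geometric statements follow by differentiating $x=\id+dn$.

For a regular polyhedron inscribed in the smooth surface $\Sigma$, the Ritz projection onto the lifted linear elements is stable in $W^{1,\infty}$ \cite[Theorem~3.2]{Demlow}. By interpolation and duality it is stable in $W^{1,r}$ and $W^{1,r'}$; see also \cite{BKL}. With the $W^{1,r}$ theory of $\Delta_\Sigma$, this gives \eqref{infsup} for such polyhedra. Moving the vertices of $\Ga_h$ to $\Pi(x_i)$ produces an inscribed $8\mu$-regular polyhedron and changes the metric by $O(\delta+h^{1-\eta})$. So \eqref{infsup} persists for small $\delta$. It implies the gradient bound in \eqref{ritz}. The $L^r$ bound follows by duality, using \eqref{pert} and $\omega\le h$.
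\end{proof}

We use the standard interpolation and inverse estimates, and superapproximation:
\[
\|g\vphi-I_h(g\vphi)\|_{1,r}\le Ch\|g\|_{C^2}\|\vphi\|_{1,r}\qquad(\vphi\in S_h).
\]
For a scalar function $g$ and a vector field $\vphi$, the product rule and integration by parts give
\begin{equation}\label{comm}
a(gn,\vphi)=a(g,n\cdot\vphi)+\int_Sg\,\bigl(\nb\cdot(A\vphi)+A:\nb\vphi\bigr).
\end{equation}
Finally, for $g\in S_h$ let $\Lambda g=4g-3\bar g$, where $\bar g$ is the mean of $g$ on each triangle. Then $(g,\vphi)_h=\int_{\Ga_h}(\Lambda g)\vphi$ for $\vphi\in S_h$. The map $\Lambda$ is bounded in $L^p$, and $|\Lambda g-g|\le Ch|\nb g|$.

\subsection{Preparation: the discrete curvature terms}

We call $(\Ga_h,H_h)$ \emph{well attached} to $S$ if $\Ga_h$ is attached and
\begin{equation}\label{well}
\|\nb R_hd\|_\infty\le h^{1+\eta},\qquad\|H_h-H\|_\infty\le h^\eta .
\end{equation}
The remaining oscillation of the polyhedron is then described by
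\[
q=\tfrac12\sum_{\text{edges }ij}(x_j-x_i)\cdot A^{ij}(x_j-x_i)\,\phi_i\phi_j,\qquad\tilde q=q-R_hq,
\]
where $A^{ij}$ is $A$ at the projected midpoint of the edge. For (a), define $E\in S_h^{3\times3}$ by
\begin{equation}\label{Ea}
E_i=-M_i^{-1}\int_{\Ga_h}\nb_{\Ga_h}\phi_i\otimes\nb_{\Ga_h}\tilde q,
\end{equation}
and let $\langle\cdot\rangle_i$ denote evaluation at $x_i$. For (b), define $\vartheta\in S_h^3$ and $E$ by
\begin{equation}\label{Eb}
\vartheta_i=M_i^{-1}\int_{\Ga_h}\phi_i\bigl(A(y_i)(x-x_i)+\nb_{\Ga_h}\tilde q\bigr),\qquad E=\nb_{\Ga_h}\vartheta,
\end{equation}
and let $\langle g\rangle_i=M_i^{-1}\int_{\Ga_h}\phi_ig$.

\begin{lemma}\label{lem:Z}
Let $(\Ga_h,H_h)$ be well attached to $S$. Then $\|Z_h\|_p\le C$. For (a) and (b) we have $\|E\|_{2p}\le C$,
\begin{equation}\label{Zab}
Z_i=\langle|A+E|^2\rangle_i+O(h^\eta)\bigl(1+\langle|E|^2\rangle_i\bigr),
\end{equation}
and $\sum_iM_i\langle E:\Psi\rangle_i=O(h^{1-\eta})\|\Psi\|_{C^1}$ for matrix fields $\Psi$. For (c), let $K_h=\sum_iK_i\phi_i$. Then
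\begin{equation}\label{Zc}
\Bigl|\int_{\Ga_h}\Lambda I_h(gK_h)\,\psi-\int_SgK\psi\Bigr|\le Ch^{1-2\eta}\|g\|_{C^1}\|\psi\|_{1,p'} .
\end{equation}
\end{lemma}

\begin{proof}
Taylor expansion on each triangle gives $d-I_hd=-q+O(h^2)$ in $W^{1,\infty}$. Apply $I-R_h$, and use \eqref{ritz}, an inverse estimate and \eqref{well}. This yields
\begin{equation}\label{dq}
\nb d=-\nb\tilde q+O(h^{1+\eta})\ \text{ in }L^\infty,\qquad\|\nb\tilde q\|_{2p}+\|\nb d\|_{2p}\le Ch .
\end{equation}
Hence $\|E\|_{2p}\le C$, and on the star of $x_i$
\begin{equation}\label{nuh}
\nu_h=n(y_i)+A(y_i)(x-x_i)+\nb_{\Ga_h}\tilde q+O(h^{1+\eta}).
\end{equation}

(a) The components of $\int_{\Ga_h}\nb_{\Ga_h}\phi_i$ are $a_h(x,\phi_i)$. By \eqref{pert}, \eqref{comm} and $x=\id+dn$,
\[
a_h(x,\phi_i)=\bigl(M_iH(y_i)+a_h(R_hd,\phi_i)\bigr)n(y_i)+O(\omega h)=M_i\bigl(H_in(y_i)+O(h^\eta)\bigr).
\]
So when we insert \eqref{nuh} into $W_i$, the term $n(y_i)$ cancels the term with $H_i$ up to $O(h^\eta)$. In the plane, $\int\nb\phi_i\otimes(x-x_i)=-M_iI$. Projecting the star to the tangent plane shows that the second term of \eqref{nuh} contributes $A(y_i)+O(h^{1-\eta})$. Thus $W_i=A(y_i)+E_i+O(h^\eta)$. The weak bound for $E$ follows from $\sum_i\Psi(y_i)\phi_i=I_h\Psi$ and \eqref{dq}.

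(b) By \eqref{nuh}, $\bar\nu_h=I_hn+\vartheta+O(h^{1+\eta})$, so that $\nb_{\Ga_h}\bar\nu_h=A+E+O(h^\eta)$. The weak bound follows from $\|\vartheta\|_{2p}\le Ch$ and integration by parts on $S$.

(c) Project the star of $x_i$ orthogonally along $n(y_i)$. The projected angles sum to $2\pi$, and each angle changes by $O(|\nu_h-n(y_i)|^2)$. So $\|K_h\|_p\le C$ by \eqref{dq}.

The angles $\tilde\alpha$ of the curved triangles $\pi(T)$ also sum to $2\pi$ at each vertex, and they differ from the flat angles $\alpha$ by $O(\omega)$. A projected edge is a curve $x(s)-d(s)n(s)$ with $x''=0$. Its geodesic curvature is therefore $k_g=O(|d'|+|d|)=O(h^{1-\eta})$. For $\vphi\in S_h$, the Gauss--Bonnet formula gives
\[
(K_h,\vphi)_h=\sum_T\sum_{x_i\in T}(\tilde\alpha-\alpha)\vphi(x_i)
=\sum_T\bar\vphi_T\Bigl(\int_{\pi(T)}K+\int_{\partial\pi(T)}k_g\Bigr)+O\Bigl(\frac\omega h\Bigr)\|\nb\vphi\|_1 .
\]
Each edge occurs twice with opposite signs. So the right-hand side equals $\int_SK\vphi+O(\omega/h)\|\nb\vphi\|_1$. To obtain \eqref{Zc}, replace $\psi$ by its Cl\'ement interpolant $\psi_h$, at a cost $O(h)\|\psi\|_{1,p'}$, and take $\vphi=I_h(g\psi_h)$.
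\end{proof}

\subsection{One time step}

From now on, the constants in $\ls$ and $O(\cdot)$ may also depend on a bound $B$, whereas $C$ and $C_\Sigma$ do not. A \emph{star vector} at $x_i$ is a combination $\xi=\sum_j\alpha_jx_j$ of the vertices in the star of $x_i$, with $\sum\alpha_j=0$ and $\sum|\alpha_j|\le4$. It is transported by keeping the coefficients fixed. Note that $|\xi-P(y_i)\xi|\le Ch^{2-\eta}$. For nearby unit vectors, $U(n,n')$ is the rotation about $n\times n'$ that takes $n$ to $n'$.

\begin{proposition}\label{prop:step}
Let $\Ga_h$ be $2\mu$-regular and attached to $S=S[u]$, with $\|u\|_{C^3}\le\delta$. Let $\|u\|_{4,p}$, $\|H_h\|_\infty$ and $\|Z_h\|_p$ be at most $B$. For $h\le h_0(B)$ the system \eqref{bgn} has a unique solution. Moreover there is a function $u^+$ such that, with $S^+=S[u^+]$ and $\dot u=(u^+-u)/\tau$, the following holds.
\begin{itemize}
\item[(i)] $\|u^+\|_{4,p}+\|\dot u\|_p\ls1$ and $\|x^+-x\|_{1,\infty}\ls\tau^{1/2}$. The new pair $(\Ga_h^+,H_h^+)$ is well attached to $S^+$.
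\item[(ii)] There is a homeomorphism $\Phi:\Ga_h\to S^+$, which moves points and changes the metric by $O(\tau^{1/2})$, such that
\begin{equation}\label{euler}
\dot u=\lambda(u^+)\bigl(\Delta_{S^+}H_{S^+}+F\bigr)+r,\qquad F=(\Lambda f_h)\circ\Phi^{-1},\qquad\|r\|_p\le h^\eta .
\end{equation}
\item[(iii)] We have $|x_i^+-x_i|\ls\tau(\|\dot u\|_{C^\gamma}+h^\eta)$. Let $n,P$ and $n^+,P^+$ be taken at the projections of $x_i$ to $S$ and of $x_i^+$ to $S^+$. Then every star vector at $x_i$ satisfies
\begin{equation}\label{star}
|P^+\xi^+-U(n,n^+)P\xi|\le C_\Sigma\,\tau\|\dot u\|_{C^\gamma}|P\xi|+\tau h^{1+\eta}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Testing the homogeneous system with $H_h^+$ and $v$ shows that both are constant. Since $\bar\nu_i=n(y_i)+O(h^{1-\eta})$, the vertex normals are nonzero and span $\R^3$, so both vanish. This is the solvability argument of \cite{BGN08}.

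(A) \emph{Reconstruction.} Let $V_h=I_h(v\cdot\bar\nu_h)$. Define $\hat H$, $\bar c\in\R^3$, $Y$ and $w$ on $S$ by
\begin{align*}
-\Delta\hat H&=J\Lambda(f_h-V_h),&\textstyle\int_S\hat H&=\textstyle\int_SH_h^+,\\
-\Delta Y&=\hat Hn-\bar c,&\textstyle\int_SY&=\textstyle\int_Sx^+,\qquad w=Y-\id,
\end{align*}
where $\bar c$ is the mean of $\hat Hn$. The first right-hand side has mean zero by \eqref{bgn1}. With $G=\hat H-H$ we have
\begin{equation}\label{weq}
-\Delta w=Gn-\bar c .
\end{equation}
Put $\N=1+\|\hat H\|_{2,p}+\|w\|_p/\tau$. Equation \eqref{bgn1} says that $a_h(H_h^+,\vphi)=a(\hat H,\vphi)$ on $S_h$. So Lemma~\ref{lem:geo} gives
\begin{equation}\label{Hhat}
\|H_h^+-\hat H\|_p\ls\omega\N,\qquad\|H_h^+-\hat H\|_{1,p}\ls h\N .
\end{equation}
Next we claim that
\[
\Bigl|(H_h^+\nu_h,\vphi)_h-\int_S\hat Hn\cdot\vphi\Bigr|\ls\omega\N\|\vphi\|_{1,p'}\qquad(\vphi\in S_h^3).
\]
The quadrature error is $O(h^2)\|\nb H_h^+\|_p\|\nb\vphi\|_{p'}$. In $J\nu_h=n-\nb d+O(\omega)$, the term with $\nb d$ is integrated by parts and bounded using $|d|\le\omega$. Together with \eqref{Hhat} this proves the claim.

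Constant test functions in \eqref{bgn2} now give $|\bar c|\ls\omega\N$. General ones, with \eqref{pert} and \eqref{infsup}, give
\begin{equation}\label{rho}
x^+=R_hY+\rho,\qquad\|\rho\|_{1,p}\ls\omega\N .
\end{equation}
Elliptic regularity in \eqref{weq} yields $\|w\|_{4,p}\ls\N$, hence $\|w\|_{j,p}\ls\tau^{1-j/4}\N$. Since $\tau v-w=x^+-Y-dn$, we have $\|\tau v-I_hw\|_p\ls\omega\N$. With $w_\perp=w\cdot n$ it follows that
\[
\|J\Lambda V_h-w_\perp/\tau\|_p\ls\bigl(\omega/\tau+h^{1-\eta}+h\tau^{-1/4}\bigr)\N\ls h^{\eps/2}\N .
\]
Also $\|f_h\|_p\ls1+\|G\|_p+\omega\N$. The definition of $\hat H$ therefore gives
\begin{equation}\label{wn}
\|w_\perp/\tau-\Delta\hat H-\Lambda f_h\|_p\ls h^{\eps/2}\N .
\end{equation}

(B) \emph{The bound $\N\ls1$.} Let $w_\top=Pw$. For tangential fields $\vphi$, \eqref{weq} and \eqref{comm} give
\[
a(w_\top,\vphi)=-\int_Sw_\perp\bigl(\nb\cdot(A\vphi)+A:\nb\vphi\bigr)-\int_S\bar c\cdot\vphi .
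\]
The form $a$ is coercive on tangential fields, because a constant vector that is everywhere tangential is zero. The $L^p$ and Schauder estimates for this elliptic system in divergence form read
\begin{equation}\label{tang}
\|w_\top\|_{1,p}\le C_\Sigma(\|w_\perp\|_p+|\bar c|),\qquad\|w_\top\|_{C^1}\le C_\Sigma(\|w_\perp\|_{C^\gamma}+|\bar c|).
\end{equation}
From $\Delta w_\perp=n\cdot\Delta w+2A:\nb w+w\cdot\Delta n$ and $A:\nb w=|A|^2w_\perp+A:\nb w_\top$ we then obtain
\[
\|G+\Delta w_\perp\|_p\ls\|w_\perp\|_p+|\bar c| .
\]
The complex function $\zeta=G+\mathrm i\tau^{-1/2}w_\perp$ satisfies
\[
(-\Delta-\mathrm i\tau^{-1/2})\zeta=(w_\perp/\tau-\Delta G)-\mathrm i\tau^{-1/2}(G+\Delta w_\perp).
\]
The $L^p$ resolvent estimate for $\Delta$, with \eqref{wn} and $\|\Delta H\|_p\ls1$, gives
\[
\tau^{-1}\|w_\perp\|_p+\tau^{-1/2}\|G\|_p+\|G\|_{2,p}\ls1+\|G\|_p+\tau^{-1/2}\|w_\perp\|_p+h^{\eps/2}\N .
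\]
By \eqref{tang} and $|\bar c|/\tau\ls h^{\eps/2}\N$, the terms on the right can be absorbed. Hence $\N\ls1$.

(C) \emph{The new smooth surface.} Let $\tilde\rho$ be a mollification of $\rho$ on $\Sigma$ at scale $\tau^{1/4}$. Then
\[
\|\tilde\rho\|_{1,p}\ls\omega,\qquad\|\tilde\rho\|_{4,p}\ls\omega\tau^{-3/4}\le\tau^{1/4},\qquad\|\rho-\tilde\rho\|_\infty\ls\omega\tau^{1/8}\le h^2 .
\]
Put $\tilde w=w+\tilde\rho$, $\Psi=\id+\tilde w$, $S^+=\Psi(S)$ and $\Phi=\Psi\circ\pi$. Including $\tilde\rho$ prevents the distance to the polyhedron from accumulating over the steps. The bounds \eqref{GN} hold for $w$ and $\tilde w$ with $s=\tau$. So $S^+=S[u^+]$ with $\|u^+\|_{4,p}\ls1$.

Let $g_\Psi$ and $n_\Psi$ be the metric and normal of $\Psi$, and let $\nb^2$ be the covariant Hessian of $S$. Then
\[
H_{S^+}\circ\Psi=-g_\Psi^{ab}\,\nb^2_{ab}\Psi\cdot n_\Psi,\qquad\hat H=-g^{ab}\,\nb^2_{ab}\Psi\cdot n+(\bar c+\Delta\tilde\rho)\cdot n .
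\]
In the algebra $W^{2,p}$, the differences $g_\Psi-g$ and $n_\Psi-n$ are $O(\|\tilde w\|_{3,p})=O(\tau^{1/4})$. Therefore
\begin{equation}\label{Hnew}
\|H_{S^+}\circ\Psi-\hat H\|_{2,p}+\|(\Delta_{S^+}H_{S^+})\circ\Psi-\Delta\hat H\|_p\ls\tau^{1/4}.
\end{equation}
The function $d_\Sigma-u\circ\Pi$ vanishes on $S$, has gradient $\lambda(u)n$ there, and equals $(u^+-u)\circ\Pi$ on $S^+$. Taylor's formula gives
\begin{equation}\label{udot}
\dot u\circ\Pi\circ\Psi=\lambda(u)\,\tilde w\cdot n/\tau+O(\tau^{1/2})\quad\text{in }C^1 .
\end{equation}
Thus $\|\dot u\|_p\ls1$, and $\|u^+\|_{C^3}\le2\delta$ by \eqref{GN}. Statement (ii) follows from \eqref{wn}, \eqref{Hnew} and \eqref{udot}. From \eqref{udot} and \eqref{tang} we also get
\begin{equation}\label{strain}
\|w_\perp\|_\infty+\|w_\top\|_{C^1}\le C_\Sigma\,\tau\|\dot u\|_{C^\gamma}+O(\tau h^{2\eta}).
\end{equation}

(D) \emph{Motion of the vertices.} Let $e=R_hd$. By \eqref{ritz} and inverse estimates,
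\[
\|e\|_p+h\|\nb e\|_p\ls h^{2-\eta},\qquad\|e\|_\infty+h\|\nb e\|_\infty\ls\omega .
\]
Apply \eqref{comm} to $g=d-e$, which is $a_h$-orthogonal to $I_h(n\cdot\vphi)$. Superapproximation and \eqref{pert} give $|a_h((d-e)n,\vphi)|\ls\omega\|\vphi\|_{1,p'}$ for $\vphi\in S_h^3$. Hence $\|R_h(dn)-I_h(en)\|_{1,p}\ls\omega$.

Now $R_h\id=x-R_h(dn)$ and $\|R_hw-I_hw\|_{1,p}\ls h\tau^{1/2}$. So \eqref{rho} becomes
\begin{equation}\label{motion}
x^+-x=I_h(w-en)+\sigma,\qquad\|\sigma\|_{1,p}\ls h\tau^{1/2},\qquad\|\sigma\|_{1,\infty}\ls\tau h^{\eps/3}.
\end{equation}
This gives $\|x^+-x\|_{1,\infty}\ls\tau^{1/2}$, so $\Ga_h^+$ is $4\mu$-regular. With \eqref{strain} it also gives the first bound in (iii).

(E) \emph{Attachment.} We have $x^+-\Psi=(R_hY-Y)+\rho-\tilde\rho$, which is $O(h^{2-2/p})$ in $L^\infty$. So $|d^+|\le h^{2-\eta}$ on $\Ga_h^+$, and the projection to $S^+$ has degree one. The normals have changed only by $O(\tau^{1/2})$. Thus $\Ga_h^+$ is attached to $S^+$. The second bound in \eqref{well} follows from \eqref{Hhat} and \eqref{Hnew}.

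By \eqref{motion}, $x^+-\Psi=(d-e)n+O(h\tau^{1/2})$ in $W^{1,p}$. The derivatives of $\Psi$ are tangent to $S^+$. The chain rule therefore gives
\[
\nb(d^+\circ x^+)=\nb(d-e)+O(h^{1-\eta}\tau^{1/2})\quad\text{in }L^p .
\]
The forms $a_h^+$ and $a_h$ differ by $O(\tau^{1/2})$, and $a_h(d-e,\cdot)=0$ on $S_h$. Hence \eqref{infsup} on $\Ga_h^+$ yields $\|\nb R_h^+d^+\|_p\ls h^{1-\eta}\tau^{1/2}\le h^{1+\eps/3}$. An inverse estimate gives the first bound in \eqref{well}.

(F) \emph{Star vectors.} Insert \eqref{motion} into $\xi^+=\sum\alpha_jx_j^+$ and expand $w\circ\pi$ at $x_i$. The Taylor remainder is $O(h^2\tau^{1/2-1/p})=O(\tau h^{1+\eps/3})$. We obtain
\[
\xi^+=P\xi+w_\perp AP\xi+\partial_{P\xi}w_\top+s\,n+O(\tau h^{1+\eps/3}),\qquad|s|\ls h\tau^{1/2},
\]
where $s$ collects $n\cdot\xi$, $\partial_{P\xi}w_\perp$ and $-\sum\alpha_je(y_j)$. Since $|n^+-n|\ls\tau^{2/3}$, we have $sP^+n=O(h\tau^{7/6})$ and $P^+P\xi=U(n,n^+)P\xi+O(h\tau^{4/3})$. Applying $P^+$ and using \eqref{strain} proves \eqref{star}.
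\end{proof}

\subsection{Stability estimate}

Write $S^m=S[u^m]$ and $\dot u^m=(u^m-u^{m-1})/\tau$ for the quantities obtained by iterating Proposition~\ref{prop:step}. Let $F^m,r^m,\Phi^m$ belong to the step that produces $u^m$. Let $X^m:\Ga_h^0\to\Ga_h^m$ be the piecewise affine map that moves the vertices. We compare functions on different polyhedra through these maps.

\begin{proposition}\label{prop:stab}
Given $\Sigma,\mu,B_0$, there are $B,T_0,h_0>0$ with the following property, for each of (a), (b), (c). Suppose that at some time level, relabelled $0$, the polyhedron is $\mu$-regular and $(\Ga_h^0,H_h^0)$ is well attached to $S[u^0]$, where $\|u^0\|_{C^3}\le\delta/2$ and $\|u^0\|_{4,p}\le B_0$.

Then for $h\le h_0$ and $0<t_m\le T_0$ the scheme is uniquely solvable, $\Ga_h^m$ is $2\mu$-regular, $(\Ga_h^m,H_h^m)$ is well attached to $S^m$, $\|u^m\|_{C^3}\le\delta$, $\|F^m\|_p\le C$, and
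\begin{equation}\label{apriori}
\|u^m\|_{4,p}+\|\dot u^m\|_p+t_m^\beta\|\dot u^m\|_{C^{2\gamma}}\le B .
\end{equation}
Along every sequence $h\to0$, a subsequence of $u^m$ converges in $C^3$ uniformly on $[0,T_0]$. The corresponding $\dot u^m$ converge in $C^\gamma$ locally uniformly on $(0,T_0]$.
\end{proposition}

\begin{proof}
We take $T_0\le1$, and $B\ge B_0$ larger than the bounds for $\|H_h\|_\infty$ and $\|Z_h\|_p$ given by \eqref{well} and Lemma~\ref{lem:Z}. The final choice of $B$ is made in (C). Suppose the bounds hold up to level $m-1$. Proposition~\ref{prop:step} gives level $m$, well attached, with $\|u^m\|_{4,p}+\|\dot u^m\|_p\ls1$ and hence $\|\dot u^m\|_{C^\gamma}\ls\tau^{-\beta}$. Lemma~\ref{lem:Z} gives $\|F^k\|_p\le C$ for $k\le m$. Below, $k<l\le m$ and $s=t_l-t_k\ge\tau$.

(A) \emph{The mesh.} By \eqref{GN} and the induction hypothesis,
\begin{equation}\label{holder}
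\|u^l-u^k\|_{C^j}\ls s^{1-j/4-1/p}\quad(j\le3),\qquad\sum_{j=k+1}^l\tau\|\dot u^j\|_{C^\gamma}\ls s^{1-\beta}.
\end{equation}
So $|x_i^l-x_i^k|\ls s^{1-\beta}$. The normals $n^k$ of $S^k$ at the projections of $x_i^k$ satisfy $|n^l-n^k|\ls s^{2/3}$.

The rotations in \eqref{star} are not absolutely summable, so we use a dyadic argument as in Young integration. We have $U(n,n')=I+n'\otimes n-n\otimes n'+O(|n'-n|^2)$. Hence for $k<j<l$
\[
|U(n^j,n^l)U(n^k,n^j)-U(n^k,n^l)|\ls s^{4/3}.
\]
Bisect the index interval repeatedly. The errors add, because the matrices are orthogonal, and they form a geometric series, because $4/3>1$. So the product of the one-step rotations from $k$ to $l$ equals $U(n^k,n^l)+O(s^{4/3})=I+O(s^{2/3})$.

Summing \eqref{star} now gives $|P^l\xi^l-P^k\xi^k|\ls hs^{2/3}$. Since $|\xi-P\xi|\ls h\tau^{1/2}$, we conclude that
\begin{equation}\label{mesh}
\|X^l-X^k\|_{1,\infty}\ls s^{1/2}.
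\end{equation}
For $T_0$ small, depending on $B$, it follows that $\Ga_h^m$ is $2\mu$-regular and $\|u^m\|_{C^3}\le\delta$.

(B) \emph{Time regularity of the forcing.} By \eqref{holder} and \eqref{mesh}, the values of $A$ at corresponding points of levels $k$ and $l$ differ by $O(s^{1/4})$. So $\|\nb(q^l-q^k)\|_\infty\ls hs^{1/4}$, while the forms $a_h^l$ and $a_h^k$ differ by $O(s^{1/2})$. Subtracting the equations for $R_hq$ and using \eqref{infsup} gives $\|\nb(\tilde q^l-\tilde q^k)\|_{2p}\ls hs^{1/4}$. For (a) and (b), Lemma~\ref{lem:Z} then yields
\begin{equation}\label{Zholder}
\|Z_h^l-Z_h^k\|_p\ls s^{1/4}+h^\eta .
\end{equation}
In all three cases $f_h=I_h(HZ_h-\frac12H^3)+O(h^\eta)$ in $L^p$. So for (a) and (b), the bound \eqref{Zholder} also holds for $\Lambda f_h$. For (c), \eqref{Zc} shows that $\Lambda f_h$ equals $Q$ up to a term $O(h^\eta)$ in $L^p$ and a term $O(h^{1-2\eta})=O(\tau^{1/2})$ in $W^{-1,p}$. Here $Q$ is H\"older continuous in time, as $A$ is.

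To pass to $\Sigma$, put $\hat\Phi^k=\Pi\circ\Phi^k\circ X^{k-1}$ for $k\ge1$. These maps are uniformly bi-Lipschitz, and $|\hat\Phi^l-\hat\Phi^k|\ls s^{1/2}$. The area elements of $S^l$ and $S^k$, pulled back by them, differ by $O(s^{1/2})$. With the maximal function $\mathcal M$, we have \cite{Hajlasz}
\[
|\psi(y)-\psi(z)|\le C|y-z|\bigl(\mathcal M|\nb\psi|(y)+\mathcal M|\nb\psi|(z)\bigr).
\]
Hence $\|\psi\circ\hat\Phi^l-\psi\circ\hat\Phi^k\|_{p'}\ls s^{1/2}\|\nb\psi\|_{p'}$. The factor $\lambda(u^k)$ and the area element of $S^k$ on $\Sigma$ are bounded in $C^2$ and H\"older continuous in time by \eqref{holder}. Changing variables to $\Ga_h^0$, we obtain for $k\ge1$
\begin{equation}\label{Fholder}
\Bigl|\int_\Sigma\bigl(\lambda(u^l)F^l-\lambda(u^k)F^k\bigr)\psi\Bigr|\ls(s^{1/4}+h^\eta)\|\psi\|_{p'}+s^{1/2}\|\psi\|_{1,p'} .
\end{equation}

(C) \emph{The parabolic estimate.} Freeze the metric $g$ of $S^m$ and let
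\[
Lz=\nb^2_{ab}\bigl(g^{ab}g^{cd}\nb^2_{cd}z\bigr)+C_0z,\qquad R=(1+\tau L)^{-1}.
\]
The operator $L$ is symmetric on $\Sigma$, and $g$ is bounded in $C^2$. For a fixed large $C_0$ it is sectorial and invertible in $L^p$ and $L^{p'}$, with domains $W^{4,p}$ and $W^{4,p'}$ and uniform constants \cite[Chapter~3]{Lunardi}. By \cite[Theorems~1.4.3 and~1.6.1]{Henry},
\[
\|L^\theta e^{-tL}\|\le Ct^{-\theta},\qquad \operatorname{dom}_{L^p}(L^\beta)\subset C^{2\gamma},\qquad\operatorname{dom}_{L^{p'}}(L^{1/3})\subset W^{1,p'} .
\]
By duality, $L^{-1/3}$ maps $W^{-1,p}$ to $L^p$. The formula $R^j=\frac1{(j-1)!}\int_0^\infty t^{j-1}e^{-t}e^{-t\tau L}\,dt$ gives $\|L^\theta R^j\|\le Ct_j^{-\theta}$ for each fixed $\theta\in[0,2)$ and all $j>\theta$.

Put $\mathcal G^j=\dot u^j+Lu^j$. By \eqref{euler} and \eqref{graph}, the fourth derivatives cancel in $\mathcal G^m$, so $\|\mathcal G^m\|_p\le C$. In $\mathcal G^j$ they have coefficients of size $O(\|u^m-u^j\|_{C^1})$. By \eqref{holder}, \eqref{Fholder} and the Hahn--Banach theorem, with $s=t_m-t_j$,
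\begin{equation}\label{split}
\mathcal G^j-\mathcal G^m=\mathcal G_1+\mathcal G_2,\qquad\|\mathcal G_1\|_p\ls s^{1/8}+h^\eta,\qquad\|\mathcal G_2\|_{-1,p}\ls s^{1/2}.
\end{equation}
The discrete variation of constants formula and $\tau\sum_{j=1}^iLR^j=1-R^i$ give, for $0\le k<m$,
\begin{equation}\label{duhamel}
\dot u^m=R^{m-k}(\mathcal G^m-Lu^k)-\tau\sum_{j=k+1}^{m-1}LR^{m-j+1}(\mathcal G^j-\mathcal G^m).
\end{equation}
By \eqref{split}, the $C^{2\gamma}$ norm of the last term is bounded by a multiple of
\[
\tau\sum_{i=1}^{m-k}\Bigl(t_i^{-1-\beta}(t_i^{1/8}+h^\eta)+t_i^{-4/3-\beta}t_i^{1/2}\Bigr)\ls t_{m-k}^{1/10}+h^{\eta/2}.
\]
Take $k=0$, and use $\|u^m\|_{4,p}\le C\|\mathcal G^m-\dot u^m\|_p$. The left-hand side of \eqref{apriori} is then at most
\[
C(1+B_0)+O\bigl(T_0^{1/10}+h^{\eta/2}\bigr),
\]
where $C$ does not depend on $B$. Choose $B\ge C(1+B_0)+1$, and then $T_0$ and $h_0$ small. This closes the induction.

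(D) \emph{Compactness.} For $u^m$ it follows from \eqref{apriori} and \eqref{holder}. For $k\ge1$ we have $\mathcal G^m-Lu^k=\dot u^k+\mathcal G^m-\mathcal G^k$. So \eqref{duhamel} and \eqref{split} give
\[
\|\dot u^m-R^{m-k}\dot u^k\|_{C^{2\gamma}}\ls t_{m-k}^{1/10}+h^{\eta/2}.
\]
The operator $R$ is an $L^2$ contraction, and $\|R^jz-z\|_2\le Ct_j\|z\|_{4,2}$. Thus $R^jz\to z$ in $L^2$ as $t_j\to0$, uniformly on bounded subsets of $C^{2\gamma}$. Away from $t=0$, the $\dot u^m$ are therefore asymptotically equicontinuous in $L^2$ and bounded in $C^{2\gamma}$. The Arzel\`a--Ascoli theorem and interpolation finish the proof.
\end{proof}

\section{Consistency}\label{sec:cons}

\subsection{Passage to the limit: proof of Theorem~\ref{thm1}}\label{sec:limit}

Take $\Sigma=\Ga^0$ and $u=0$. The inscribed polyhedron satisfies $|d|+h|\nu_h-n|\le Ch^2$. So it is attached, and the computations in the proof of Lemma~\ref{lem:Z} show that $Z_h^0$ is bounded. After one step, Proposition~\ref{prop:step} gives a $2\mu_0$-regular, well attached pair, with $u^1$ bounded in $W^{4,p}$ and $u^1\to0$ in $C^3$. We apply Proposition~\ref{prop:stab} from this level. It gives solvability, mesh regularity and a limit $u$ in the stated class with $u(0)=0$. Convergence of the normals and of $H_h$ follows from Lemma~\ref{lem:geo} and \eqref{well}.

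For smooth $\psi$, the sums in \eqref{defD} are asymptotically equicontinuous in time, by \eqref{Zholder} and \eqref{mesh}. Since $Z_h$ is bounded in $L^p$, they converge uniformly in time along a further subsequence. By Lemma~\ref{lem:Z} the mixed term $2A:E$ tends weakly to zero. So the limit is $|A|^2+D$, where $D\ge0$ is the weak limit of $\langle|E|^2\rangle_i$. Hence $F^m\rightharpoonup Q+HD$. By \eqref{graph}, the $C^3$ convergence and the weak $W^{4,p}$ convergence allow us to pass to the limit in \eqref{euler}. This gives \eqref{limit}. For (c), the same argument with \eqref{Zc} gives \eqref{limit} with $D=0$.

Let $u_W$ describe the smooth Willmore flow, after decreasing $T_0$ if necessary. If $u=u_W$, then $HD=0$. Conversely, let $HD=0$ and $z=u-u_W$. By \eqref{graph},
\[
|\partial_tz+\Delta_\Sigma^2z|\le C_\Sigma\delta|\nb^4z|+C'\bigl(|z|+\dots+|\nb^3z|\bigr).
\]
For small $\delta$, testing with $z+\Delta_\Sigma^2z$ and interpolating gives $\frac d{dt}(\|z\|_2^2+\|\Delta_\Sigma z\|_2^2)\le C''\|z\|_{2,2}^2$. Hence $z=0$. \qed

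\subsection{The defect on refined meshes}\label{sec:cells}

The Ritz projection in $\tilde q$ is nonlocal. The next lemma replaces it by a local corrector.

\begin{lemma}\label{lem:corr}
Let $c_h\in S_h$ with $|c_h|\le Ch^2$. Suppose that $a_h(q+c_h,\phi_i)=o(h^2)$, uniformly outside a set of vertices of total mass $o(1)$. Then replacing $\tilde q$ by $q+c_h$ in \eqref{Ea} or \eqref{Eb} changes $E$ by $o(1)$ in $L^2$.
\end{lemma}

\begin{proof}
The function $\psi=R_h(q+c_h)=q+c_h-\tilde q$ satisfies $\|\psi\|_2\le Ch^2$ by \eqref{ritz}. At all vertices $a_h(q+c_h,\phi_i)=O(h^2)$. So
\[
a_h(\psi,\psi)=\sum_i\psi(x_i)\,a_h(q+c_h,\phi_i)=o(1)\|\psi\|_2=o(h^2).
\]
Thus $\|\nb\psi\|_2=o(h)$, which proves the claim.
\end{proof}

Vertices near macro edges have total mass $O(h)$. At levels $0$ and $1$, every other star is within $o(h)$ of an affine image of a star of the periodic pattern. We may therefore compute in the tangent plane with $A$ frozen, at a relative cost $o(1)$. There $q=I_h\mathsf g-\mathsf g$ with $\mathsf g(x)=\frac12x\cdot Ax$. The periodic correctors below depend continuously on the point of the macro face. They define functions $c_h$ as in Lemma~\ref{lem:corr}.

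\medskip\noindent\emph{Red meshes.} The function $q$ is periodic and even, and all $\phi_i$ are translates of one another. Since $\sum_i\phi_i=1$, we get $\int\nb\phi_i\otimes\nb q=0$. So $c_h=0$ is a corrector, and $E=0$ for (a). For (b), the central symmetry of the star gives $\vartheta_i=0$. Thus $D=0$. This argument applies at every level at which the stars away from the macro edges are within $o(h)$ of affine images of the lattice star.

\medskip\noindent\emph{Bisection meshes with (a).} Use lattice coordinates, with basis $e_1,e_2$ scaled to the mesh and with unit cell area. Let $\varsigma_i=1$ at vertices of valence eight and $\varsigma_i=-1$ at vertices of valence four. Then $M_i=1+\varsigma_i/3$.

Consider the matrix $\mathcal H_i(z)=\bigl(-\int\partial_a\phi_i\,\partial_bz\bigr)_{ab}$. Integration by parts gives $\mathcal H_i(\mathsf g)=M_i(A_{ab})$. For $z\in S_h$, the diagonal entries are the second differences along the axes. Place the origin at $x_i$. The off-diagonal entries vanish if $z$ is even in both variables. For the interpolant of the product of the two coordinates they equal $2$ at valence eight and $0$ at valence four. With $c_h(x_i)=-\varsigma_i\varrho/12$ we find
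\[
\mathcal H_i(I_h\mathsf g+c_h)=(A_{ab})+\varsigma_i\begin{pmatrix}\varrho/3&A_{12}\\A_{12}&\varrho/3\end{pmatrix},\qquad
M_i^{-1}\mathcal H_i(q+c_h)=\frac{\varsigma_i}{3+\varsigma_i}\,\Theta,
\]
with $\Theta$ as in \eqref{D0}. The corrector equation says that the trace of this form vanishes, which is the definition of $\varrho$. So $E=\Theta/4$ on two thirds of the mass and $E=-\Theta/2$ on one third. Therefore
\[
D(0)=\bigl(\tfrac23\cdot\tfrac1{16}+\tfrac13\cdot\tfrac14\bigr)|\Theta|^2=\tfrac18|\Theta|^2 .
\]
This proves \eqref{D0}. The defect vanishes only where $A_{12}=0$ and $A_{11}=A_{22}$. At such points the second fundamental form is a multiple of the metric that makes the face right isosceles.

\medskip\noindent\emph{Centroid meshes with (b).} Set $c_h=0$ at the lattice vertices, and choose its values at the centroids so that the corrector equation holds there. It then holds at the lattice vertices too, by periodicity and $\sum_i\phi_i=1$. The corrector is even, so $\vartheta=0$ at the lattice vertices.

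Let $z$ be the centroid of a lattice triangle $T$, with barycentric coordinates $\lambda_k$ and opposite edge vectors $\xi_k$. The weighted mean of $\nb(I_h\mathsf g+c_h)$ at $z$ is its mean over $T$, which depends only on the values at the corners. Hence
\[
\vartheta(z)=-\tfrac16\sum_{k=1}^3(\xi_k\cdot A\xi_k)\,\nb\lambda_k .
\]
The defect $D(0)$ is the cell average of $|\nb\vartheta|^2$. It vanishes only where the three numbers $\xi_k\cdot A\xi_k$ agree. At such points the second fundamental form is a multiple of the metric that makes the face equilateral.

\subsection{Proof of Theorem~\ref{thm2}}

The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:rigid}
Give each face of a macro triangulation of $\Ga^0$ the metric of some Euclidean triangle. Then in some face there is a point at which $H\ne0$ and the second fundamental form is not a multiple of that metric.
\end{lemma}

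By Section~\ref{sec:cells}, $D(0)$ is the same for all subsequential limits and is continuous on each face. By Lemma~\ref{lem:rigid}, $c_0=\int_{\Ga^0}H^2D(0)>0$. Let $H^0$ be the mean curvature of $\Ga^0$. For any limit $u$,
\[
\frac d{dt}\int_{\Ga^0}(u-u_W)H^0=\int_{\Ga^0}\Bigl(\lambda(u)\,(\Delta H+Q+HD)[u]-\lambda(u_W)\,(\Delta H+Q)[u_W]\Bigr)H^0 .
\]
After one integration by parts, only derivatives of $u$ up to order three occur. By \eqref{holder}, \eqref{mesh} and \eqref{Zholder}, the right-hand side tends to $c_0$ as $t\to0$, uniformly over all limits. So $\int(u-u_W)H^0\ge c_0t/2$ for $t\le T_1$. For graphs that are small in $C^1$, the Hausdorff distance is comparable to $\|u-u_W\|_\infty$. Every sequence has a convergent subsequence, so the bound on the lower limit follows. \qed

\subsection{Proof of Theorem~\ref{thm3}}

We apply Proposition~\ref{prop:stab} repeatedly, with $\Sigma=\Ga(s)$ and $s\in[0,T]$. All constants can be chosen uniformly on this compact family. We must show that $\mu$ and $B_0$ need not grow from one stage to the next.

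On a time interval of fixed length after $s$, the Willmore flow is a graph $u_W$ over $\Ga(s)$ with $\|\partial_tu_W\|_{C^\gamma}\le C_W$. Put $C_1=C_\Sigma C_W$ and $\mu=2\mu_0e^{C_1T}$. Note that $C_1$ does not depend on $\mu$. We claim that at the beginning of each stage, at a level $k$ with $t_k\to s$, the following holds:
\begin{itemize}
\item[(1)] the numerical solution is well attached to a graph over $\Ga(s)$ that tends to zero in $C^3$ and has $W^{4,p}$ norm at most $B_0$;
\item[(2)] $e^{-C_1s}|\xi^0|-o(h)\le|\xi^k|\le e^{C_1s}|\xi^0|+o(h)$, uniformly for all star vectors.
\end{itemize}
For $s=0$ and $k=1$ this was shown in Section~\ref{sec:limit} and Proposition~\ref{prop:step}(i). Property (2) implies that $\Ga_h^k$ is $\mu$-regular. So Proposition~\ref{prop:stab} applies on an interval of fixed length $T_0$, which we take shorter than the interval above. As in Section~\ref{sec:limit}, each subsequential limit solves \eqref{limit} with initial surface $\Ga(s)$.

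In case (ii) we have $D=0$. In case (i), each affine relation among the vertices of a lattice star defines a star vector with $|\xi^0|=o(h)$. By (2), \eqref{star} and \eqref{apriori}, these vectors remain $o(h)$ throughout the stage. So the stars remain within $o(h)$ of affine images of the lattice star, and $D=0$ by Section~\ref{sec:cells}. In both cases every limit is $u_W$. Hence the whole family converges on this stage.

By Proposition~\ref{prop:stab}, $\dot u^m\to\partial_tu_W$ in $C^\gamma$, locally uniformly after the start of the stage. With \eqref{apriori} this gives
\[
\limsup_{h\to0}\sum_m\tau\|\dot u^m\|_{C^\gamma}\le C_WT_0 .
\]
Then \eqref{star} gives (2) at the end of the stage.

At the last level of the stage, \eqref{euler} and $\|F^m\|_p\le C$ give $\|\Delta_{S^m}H_{S^m}\|_p\le C(1+C_W)$, with $C$ independent of $B_0$. Write $S^m$ as a graph over $\Ga(s+T_0)$. This graph tends to zero in $C^3$. By \eqref{graph} and elliptic regularity, its $W^{4,p}$ norm is bounded independently of $B_0$. So (1) is reproduced if $B_0$ was chosen larger than this bound and than the bound after the first step. Finitely many stages cover $[0,T]$. \qed

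\section*{Appendix: Proof of Lemma~\ref{lem:rigid}}

Suppose that the second fundamental form is a multiple of the face metric wherever $H\ne0$. Then $K>0$ at these points. So $H=0$ on the open set $\Omega=\{K<0\}$, and the Hopf differential is holomorphic and nonzero there. On $\partial\Omega$ we have $H=K=0$, hence $A=0$. The Hopf differential, extended by zero outside $\Omega$, is therefore continuous.

By Rad\'o's theorem \cite[Theorem~12.14]{Rudin}, a continuous function that is holomorphic off its zero set is holomorphic. The extension vanishes on the nonempty open set $\{K>0\}$, so it vanishes identically. Thus $\Omega$ is empty. It follows that $K\ge0$, that $\chi(\Ga^0)>0$, and that $A=0$ wherever $H=0$. In particular, the second fundamental form is a multiple of the face metric everywhere.

The face metrics are comparable to the metric of $\Ga^0$, so $|A|^2\le CK$. The Gauss map is thus a nonconstant quasiregular map. By the Sto\"ilow factorization \cite[Section~5.5]{AIM} its fibres are discrete. Hence $A$ does not vanish identically on any arc, and $A\ne0$ on a dense subset of each macro edge. At these points the metrics of the two adjacent faces are proportional on the tangent plane. By continuity this holds on the closed edge.

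At a macro vertex, all adjacent face metrics therefore define the same angles, and the Euclidean angles of these faces sum to $2\pi$. Summing over the vertices shows that there are twice as many faces as vertices. This means $\chi(\Ga^0)=0$, a contradiction. \qed

\end{document}
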